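\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\NN{\mathbb N}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\RR{\mathbb R}
\def\CC{\mathbb C}\def\FF{\mathbb F}\def\PP{\mathbb P}\def\EE{\mathbb E}
\def\va{\boldsymbol a}\def\vc{\boldsymbol c}\def\vm{\boldsymbol m}
\def\vu{\boldsymbol u}\def\vv{\boldsymbol v}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cJ{\mathcal J}
\def\cL{\mathcal L}\def\cP{\mathcal P}\def\cQ{\mathcal Q}\def\cS{\mathcal S}
\def\cU{\mathcal U}
\def\SL{\operatorname{SL}}\def\GL{\operatorname{GL}}\def\Ad{\operatorname{Ad}}
\def\End{\operatorname{End}}\def\vol{\operatorname{vol}}
\def\gl{\mathfrak{gl}}\def\fsl{\mathfrak{sl}}
\def\GamG{\Gamma\backslash G}

\title{Frobenius numbers of smooth numbers and perfect powers}
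\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Marklof found the limit distribution of the Frobenius number of a random integer vector in dimension $d\geq 3$. We prove that the same law holds on very thin sets: for vectors whose coefficients are $(\log T)^C$-smooth numbers up to $T$, with any $C>1$, for vectors of squares, and for vectors of $k$th powers if $d\geq 2^k$. These results follow from a general equidistribution theorem for lattices defined by congruences, which also applies to the cotangent lattices of toric varieties. The proof uses no flow on the space of lattices. It combines (a) a height argument, which shows that exchanging prime factors moves a reduced basis in all directions, with (b) an entropy argument, which turns these dependent moves into an expanding random walk modulo a further prime factor.
\end{abstract}

\maketitle

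\section{Introduction}

The Frobenius number $F(\va)$ of a vector $\va\in\NN^d$ with coprime coefficients is the largest integer outside the semigroup $\{\vm\cdot\va:\vm\in\ZZ_{\geq0}^d\}$. Let $d\geq3$, and put
\begin{equation}
\widehat F(\va)=\frac{F(\va)}{(a_1\cdots a_d)^{1/(d-1)}} .
\end{equation}
Marklof \cite{Marklof} proved that, if $\va$ is drawn from a large dilate of a fixed domain, the probability that $\widehat F(\va)>R$ converges to
\begin{equation}
\Psi_d(R)=\mu\{\Lambda:\rho(\Lambda)>R\}.
\end{equation}
Here $\mu$ is the invariant probability measure on the space of unimodular lattices in $\RR^{d-1}$, and $\rho(\Lambda)$ is the covering radius of the standard simplex with respect to $\Lambda$.

The question addressed in this paper is how little randomness this law requires. We show that it persists on sets of arbitrarily small polynomial size. Fix $k\in\NN$. For $\vu\in\NN^d$ let $\va(\vu)$ be the primitive integer vector on the ray through $(u_1^k,\ldots,u_d^k)$. Given $C>1$, let $\cS_T$ be the set of positive integers up to $T$ with no prime factor above $(\log T)^C$.

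\begin{thm}\label{thm1}
Let $d\geq3$, $k\geq1$ and $C>1$. For every $R\geq0$,
\begin{equation}
\lim_{T\to\infty}\frac1{|\cS_T|^d}\,\#\big\{\vu\in\cS_T^d:\widehat F(\va(\vu))>R\big\}=\Psi_d(R).
\end{equation}
\end{thm}

Since $|\cS_T|=T^{1-1/C+o(1)}$, the range $C>1$ is the whole range in which $\cS_T$ has polynomial size. Our second result has no smoothness condition.

\begin{thm}\label{thm2}
Let $d\geq3$, and assume $k=2$ or $d\geq2^k$. Let $\cD\subset\RR_{\geq0}^d$ be bounded and Jordan measurable. For every $R\geq0$,
\begin{equation}
\lim_{T\to\infty}\frac1{T^d}\,\#\big\{\vu\in\NN^d\cap T\cD:\gcd(\vu)=1,\ \widehat F(u_1^k,\ldots,u_d^k)>R\big\}=\frac{\vol(\cD)}{\zeta(d)}\,\Psi_d(R).
\end{equation}
\end{thm}

For $k=1$ this is a new proof of the convergence in \cite{Marklof}; see \cite{Li}, \cite{Strom} for the rate in that case and for properties of $\Psi_d$. The earlier results for thinner sets that we know of concern vectors with one fixed coefficient \cite{Ustinov}, \cite{EMSS}, and vectors on quadrics or on orbits of $\SL(2,\ZZ)$ \cite{BKL} (cf.\ also \cite{AES}). These are orbits of arithmetic groups, to which harmonic analysis or measure rigidity can be applied. No such description is available for the sets above. The circle method, on the other hand, reaches ternary linear equations in $\cS_T$ only when $C$ is large \cite{Harper}.

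We do not prove Theorem \ref{thm2} for $k\geq3$ and $d<2^k$. The only missing ingredient is a counting estimate, Lemma \ref{lemCount}, which says that the equation $\sum c_ju_j^k=0$ rarely has an abnormally small solution $\vc$.

Both theorems are deduced in Section \ref{secLat} from the equidistribution of a general class of lattices defined by congruences (Theorem \ref{thm3}). The idea is as follows. Multiplying $u_1$ by a prime $\ell$ replaces the lattice by a Hecke neighbour. Which neighbour occurs is determined by a reduced basis of the lattice, taken modulo $\ell^k$. It thus suffices to randomize this basis modulo $\ell^k$, and we do so by exchanging other prime factors of $\vu$. Section \ref{secHeight} shows that the resulting changes of basis generate a large group, and Section \ref{secExp} converts this into a spectral gap modulo $\ell^k$. Successive changes of basis are not independent. This difficulty is removed in Section \ref{secBox} by conditioning on a small amount of information. Sections \ref{secSmooth} and \ref{secPow} supply the required control of the cusp for smooth numbers and for powers.

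The exchange of prime factors has its origin in the work of Hooley, Daboussi and K\'atai \cite{Hooley}, \cite{Katai}; see also \cite{BSZ}, and \cite{KS} for equidistribution on tori. The conditioning device is the pinning lemma of \cite{Montanari}, \cite{RT}. The spectral gap is obtained by the method of Bourgain and Gamburd \cite{BG}.

\section{Lattices defined by congruences}\label{secLat}

Let $n\geq2$, $G=\SL(n,\RR)$ and $\Gamma=\SL(n,\ZZ)$, and let $\mu$ be the invariant probability measure on $\GamG$. Lattices consist of row vectors, and $[\Lambda]\in\GamG$ denotes the dilate of $\Lambda$ of covolume one. Fix primitive column vectors $\nu_1,\ldots,\nu_N\in\ZZ^n$, which we regard as linear forms $\nu_j(\vm)=\vm\nu_j$. For $\vu\in\NN^N$ set
\begin{equation}
\Lambda(\vu)=\{\vm\in\ZZ^n: u_j^k\mid\nu_j(\vm)\text{ for } j=1,\ldots,N\}.
\end{equation}
The forms are called \emph{stable} for the weights $\theta_1,\ldots,\theta_N\in(0,1]$ if
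\begin{equation}\label{stable}
\sum_{j:\ \nu_j|_W\neq0}\theta_j>\frac{\dim W}{n}\sum_{j=1}^N\theta_j
\qquad\text{for all subspaces } 0\neq W\subsetneq\RR^n .
\end{equation}
The basic example has $N=n+1$, all weights equal to $1$, and the forms
\begin{equation}\label{frob}
m_1,\quad\ldots,\quad m_n,\quad -m_1-\cdots-m_n .
\end{equation}
It is stable because at least $\dim W+1$ of these forms are non-zero on $W$.

\begin{thm}\label{thm3}
Assume \eqref{stable}. Let $\vu$ be uniformly distributed in $\cU_T$, in one of the following situations.
\begin{enumerate}
\item[(i)] $k$ is arbitrary, all $\theta_j=1$, and $\cU_T=\cS_T^N$ with $C>1$.
\item[(ii)] $k=1$, and $\cU_T=\{\vu\in\NN^N:u_j\leq\xi_jT^{\theta_j}\text{ for all }j\}$ with fixed $\xi_j\in(0,1]$.
\item[(iii)] The forms are \eqref{frob}, all $\theta_j=1$, $\cU_T$ is as in {\rm(ii)}, and $k=2$ or $N\geq2^k$.
\end{enumerate}
Then, for every bounded continuous $\varphi:\GamG\to\RR$,
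\begin{equation}
\lim_{T\to\infty}\EE\,\varphi([\Lambda(\vu)])=\int_{\GamG}\varphi\,d\mu .
\end{equation}
This remains true if we impose coprimality conditions on the coefficients of $\vu$, provided that their probability is bounded away from zero.
\end{thm}

\begin{remark}
For the forms \eqref{frob}, case (ii) is the equidistribution of orthogonal lattices proved by Schmidt \cite{Schmidt} and Marklof \cite{Marklof}. If the $\nu_j$ generate the rays of a smooth projective split toric variety and $k=1$, then $\Lambda(\vu)$ is the cotangent lattice at the rational point with Cox coordinates $\vu$. Such lattices are the subject of Peyre's freeness programme \cite{Peyre}; for Grassmannians see \cite{BHW}.
\end{remark}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Take the forms \eqref{frob} with $N=d$. Let $\va=\va(\vu)$. The lattice $\{\vm:a_j\mid\nu_j(\vm)\text{ for all }j\}$ has covolume $a_1\cdots a_d$ and is a dilate of $\Lambda(\vu)$. By Kannan's formula \cite{Kannan}, the covering radius of the standard simplex with respect to this lattice is $F(\va)+\sum a_j$. Thus
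\begin{equation}
\widehat F(\va)=\rho([\Lambda(\vu)])-\frac{a_1+\cdots+a_d}{(a_1\cdots a_d)^{1/(d-1)}} .
\end{equation}
The last term tends to zero in probability. Indeed the ratios $a_i/a_j$ are bounded in probability (for $\cS_T$ see \eqref{HT} below), and each fixed ray has probability $o(1)$. By \cite[Sections 5--7]{Marklof}, $\rho$ is continuous and its level sets have measure zero. Hence (i) gives Theorem \ref{thm1}. Cases (ii) and (iii) give Theorem \ref{thm2} for $\cD=\prod(0,\xi_j]$. General $\cD$ follow by scaling, inclusion--exclusion and approximation.
\end{proof}

To prove Theorem \ref{thm3} we will cut $\cU_T$ into product sets. Put
\begin{equation}
D=1+(n^2-1)^2,\qquad h=ND,\qquad J=rh,
\end{equation}
where $r=r(n,k)$ will be chosen in Section \ref{secBox}. The \emph{type} of $i\in\{1,\ldots,J\}$ is the index $j(i)\in\{1,\ldots,N\}$ congruent to $i$ modulo $N$.

Fix $\gamma\in(0,1)$ and $s\in\NN$. A \emph{box} with parameters $L,T$ consists of a base point $\vv\in\NN^N$ and pairwise disjoint sets of primes
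\[
\cP_{i,1},\ldots,\cP_{i,m_i}\quad(1\leq i\leq J),\qquad \cL_1,\ldots,\cL_s .
\]
Each set lies in an interval $[z,2z]$ with $z\geq L$, and contains no divisor of $v_1\cdots v_N$. Let $\cQ_i$ be the set of products $p_1\cdots p_{m_i}$ with $p_a\in\cP_{i,a}$. Put $P_i=\min\cQ_i$, so that $\cQ_i\subset[P_i,P_i^2]$, and put $P_{J+1}=L$. For $q_a\in\cQ_a$ and $\ell_a\in\cL_a$ we write
\begin{equation}\label{partial}
\Lambda(q_1,\ldots,q_i;\ell_1,\ldots,\ell_t)=\Lambda(\vu),
\end{equation}
where $\vu$ is obtained from $\vv$ by multiplying coefficient $j(a)$ by $q_a$ for each $a\leq i$, and the first coefficient by $\ell_1\cdots\ell_t$. We require:
\begin{enumerate}
\item[(B1)] all these vectors $\vu$ have coefficients at most $T$;
\item[(B2)] $\cL_t\subset[L,2L]$, $|\cL_t|\geq L^{1/2}$, and $|\cP_{i,a}|\geq(\max\cP_{i,a})^\gamma\log T$;
\item[(B3)] $\log P_1\leq L^{1/10}$, and $\log P_i\geq(\log L)^3\log P_{i+1}$ for $1\leq i\leq J$.
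\end{enumerate}

A lattice is \emph{$K$-balanced} if it equals $\ZZ^nM$, where $\det M>0$ and $\widetilde M=(\det M)^{-1/n}M$ satisfies $\|\widetilde M^{\pm1}\|\leq K$. Let $\lambda_1$ denote the length of a shortest non-zero vector. By Minkowski reduction, $\lambda_1([\Lambda])\geq K^{-1/n}$ implies that $\Lambda$ is $K$-balanced, once $K$ is large.

\begin{thm}\label{thmBox}
Assume \eqref{stable}. There is $\epsilon_0=\epsilon_0(n,k)>0$ with the following property. Choose the $q_i$ and $\ell_t$ in a box independently and uniformly. Let $K=L^{\epsilon_0s}$, and let $\delta$ be the probability that one of the lattices \eqref{partial} with $0\leq i\leq J$, $0\leq t<s$ is not $K$-balanced. Then for $\varphi\in C_c(\GamG)$,
\begin{equation}
\EE\,\varphi([\Lambda(q_1,\ldots,q_J;\ell_1,\ldots,\ell_s)])=\int\varphi\,d\mu+O(\delta)+o(1)
\end{equation}
as $L\to\infty$, uniformly in $T$ and in the box.
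\end{thm}

Boxes arise from the following \emph{marking procedure}. Suppose we are given disjoint sets of primes $\cJ$, each assigned to one coefficient of $\vu$. Let $\omega_\cJ(\vu)$ count the primes in $\cJ$ that divide this coefficient and divide $u_1\cdots u_N$ exactly once. If every $\omega_\cJ(\vu)$ is positive, mark one such prime $p_\cJ$ uniformly at random in each $\cJ$, and let $\vv$ be the vector left after deleting the marked primes. An outcome $(\vv,(p_\cJ))$ with $p_\cJ\nmid v_1\cdots v_N$ and $\vu\in\cU_T$ has probability
\begin{equation}\label{mark}
|\cU_T|^{-1}\prod_\cJ(1+\omega_\cJ(\vv))^{-1}.
\end{equation}
This does not depend on the $p_\cJ$. Given $\vv$, the marked primes are therefore independent and uniform on any product set of primes not dividing $v_1\cdots v_N$ which keeps $\vu$ in $\cU_T$. Coprimality conditions on $\vu$ are constant on such a set. This accounts for the last assertion of Theorem \ref{thm3}.

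\section{Heights and changes of basis}\label{secHeight}

In this and the next two sections we fix a box. Implied constants may depend on $k,\gamma,s$ and the forms, $K=L^{O(1)}$, and $L$ is large.

The tuples $x=(q_1,\ldots,q_i)$, $0\leq i\leq J$, are the vertices of level $i$ in a rooted tree. Let $\Lambda_x$ be the lattice \eqref{partial} with $t=0$. Call $x$ \emph{good} if the lattices of $x$ and of all its ancestors are $K$-balanced, and in that case fix a basis $M_x$ of $\Lambda_x$ as in the definition. Its entries are $T^{O(1)}$. If $x$ has level $i$ and $z$ is a good descendant of $x$, then
\begin{equation}\label{step}
M_zM_x^{-1}\text{ is an integer matrix with entries }P_{i+1}^{O(1)} .
\end{equation}
We group the levels into $r$ blocks of length $h$, and put $Q_b=P_{bh}$.

For a set $B$ of good vertices, let $\cA(B)\subset\End(\gl_n(\QQ))$ be the $\QQ$-algebra generated by the maps $\Ad(M_z^{-1}M_{z'})$ with $z,z'\in B$. By Burnside's theorem the span of $\Ad(\GL(n,\QQ))$ is $\cA_*=\QQ\oplus\End(\fsl_n(\QQ))$, which has dimension $D$. The aim of this section is to show that $\cA(B)=\cA_*$ unless $B$ is very small.

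A subalgebra of dimension $e$ determines a line in $V=\bigwedge^e\End(\gl_n(\QQ))$. Scalar matrices act trivially on $V$. Every basis of $\QQ^n$ induces a basis of $V$, and the $\ZZ$-span $V(\Lambda)$ of the latter depends only on the lattice $\Lambda$ spanned by the former. For each $j$ choose a basis $e_1,\ldots,e_n$ of $\ZZ^n$ with $\nu_j(e_1)=1$ and $\nu_j(e_a)=0$ for $a>1$. An element of the induced basis of $V$ has \emph{$j$-weight} $\sigma$ if it is multiplied by $t^\sigma$ when $e_1$ is multiplied by $t$. We have $|\sigma|\leq2D$. Let $V_j^-$ be the span of the basis elements of $j$-weight at most $0$. Adding an element of $\ker\nu_j$ to $e_1$ changes each basis element by terms of lower weight, so $V_j^-$ depends only on $\ker\nu_j$.

\begin{lem}\label{lemKN}
A vector $w\in\bigcap_jV_j^-$ is fixed by $\GL(n,\CC)$.
\end{lem}

\begin{proof}
We use an argument of Kempf--Ness type \cite{KN}. By \eqref{stable} the forms have no common zero, so $\sum_j\nu_j(\vm)\nu_j(\vm')$ is an inner product on $\RR^n$. Let $\pi_j$ be the orthogonal projection with kernel $\ker\nu_j$. By construction $\sum t_j\pi_j=1$ with certain $t_j>0$. As an element of $\gl_n(\RR)$, $\pi_j$ acts on $V\otimes\RR$ by a symmetric operator, and $V_j^-\otimes\RR$ is the sum of its eigenspaces with eigenvalue at most $0$. The identity acts as zero. Thus
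\[
0=\sum_jt_j\langle\pi_jw,w\rangle
\]
is a sum of non-positive terms, and it follows that $\pi_jw=0$ for all $j$.

It remains to see that the $\pi_j$ generate the Lie algebra $\gl_n(\RR)$. Suppose the algebra they generate contains $\gl(U)$, extended by zero on $U^\perp$, for some $0\neq U\subsetneq\RR^n$. This holds when $U$ is the image of $\pi_1$. If the image of every $\pi_j$ lay in $U$ or $U^\perp$, adding the inequalities \eqref{stable} for these two subspaces would give a contradiction. So some $\pi_j$ has image $\RR(f+f')$ with $0\neq f\in U$ and $0\neq f'\in U^\perp$. Decomposing $\pi_j$ into eigenvectors of $\operatorname{ad}(1_U)$ yields $f\otimes f'$, $f'\otimes f$ and $f\otimes f+f'\otimes f'$. Together with $\gl(U)$, these generate $\gl(U+\RR f')$. The claim follows by induction.
\end{proof}

Set $\beta=\gamma/(25(2Dk+1))$.

\begin{lem}\label{lemDense}
Let $x_0$ have level $(b-1)h$. Let $B$ be a set of good vertices which makes up a proportion at least $Q_b^{-4\beta}$ of the descendants of $x_0$ of level $bh$. Then $\cA(B)=\cA_*$.
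\end{lem}

\begin{proof}
{\bf Step 1: Prune the tree.} Working upwards from $B$, delete every vertex, with its descendants, if the proportion of its children that survive is below $Q_b^{-4\beta}/(2h)$. At most half of $B$ is lost. We are left with a tree rooted at $x_0$ in which every vertex of level less than $bh$ retains at least this proportion of its children. Let $\cA_x$ be the algebra of the set of surviving elements of $B$ below $x$. It can only shrink as we descend. We claim:

\emph{If $x$ has level at most $bh-N$ and $\cA_x\neq\cA_*$, then $\cA_z\subsetneq\cA_x$ for some $z$ at most $N$ levels below $x$.}

Since $h=ND$, repeated use of the claim shows that $\cA_{x_0}=\cA_*$.

{\bf Step 2: Choose a type.} The vertex $x$ has at least two children, because $|\cQ_i|\geq P_i^\gamma$. Take leaves $z,z'$ below different children. For a suitable prime $p$ we have $\Lambda_z\otimes\ZZ_p=\ZZ_p^n$, while $\Lambda_{z'}\otimes\ZZ_p$ has cyclic quotient of order $p^k$. Hence $M_z^{-1}M_{z'}$ is not scalar.

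Let $w$ be a primitive vector of $V(\ZZ^n)$ on the line defined by $\cA_x$. If $w$ were fixed by $\GL(n,\CC)$, then $\{g:\Ad g\in\cA_x\otimes\CC\}$ would be a non-trivial normal subgroup of the simple group $\operatorname{PGL}(n,\CC)$, and we would have $\cA_x=\cA_*$. By Lemma \ref{lemKN} there is therefore a type $j$ such that $w$ has a coordinate $w_0\neq0$ of positive $j$-weight. The algebra $\cA_x$ has a basis of words of length at most $D$ in its generators. Thus $|w_0|\leq T^{O(1)}$, and $w_0$ has $O(\log T)$ prime factors.

{\bf Step 3: Choose a child.} Descend from $x$ by fewer than $N$ levels to a vertex $x'$ whose children have a level $i$ of type $j$. By (B2),
\[
\EE_{q\in\cQ_i}\gcd(q,w_0)^{\gamma/2}\leq\big(1+O(L^{-\gamma/2})\big)^{m_i}=P_i^{o(1)} .
\]
So the proportion of $q\in\cQ_i$ with $\gcd(q,w_0)^{2Dk+1}>P_i^{1/2}$ is at most $P_i^{-5\beta}$. This is less than $Q_b^{-4\beta}/(2h)$. Hence $x'$ has a surviving child $z=(x',q)$ with $\gcd(q,w_0)^{2Dk+1}\leq P_i^{1/2}$.

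{\bf Step 4: Compare heights.} The \emph{height at $z$} of a subalgebra is the maximum norm of a primitive vector of $V(\Lambda_z)$ on the corresponding line, in the coordinates given by $M_z$. In these coordinates $\cA_z$ is generated by maps $\Ad(S^{-1}S')$ with $S,S'$ as in \eqref{step}. Its height at $z$ is thus at most $P_{i+1}^{O(1)}=P_i^{o(1)}$.

Now consider $\cA_x$. Let $w'$ and $tw'$, with $t>0$, be primitive vectors of $V(\Lambda_{x'})$ and $V(\Lambda_z)$ on $\QQ w$. Then $t$ is a unit at all primes not dividing $q$. If $p\mid q$, then $\Lambda_{x'}\otimes\ZZ_p=\ZZ_p^n$, and $\Lambda_z\otimes\ZZ_p$ has the basis $p^ke_1,e_2,\ldots,e_n$. So $V(\Lambda_z)\otimes\ZZ_p$ is obtained by multiplying each basis element of $j$-weight $\sigma$ by $p^{k\sigma}$. The $p$-adic valuation of $t$ is therefore at least $-2Dk$, and at least $1$ if $p\nmid w_0$. This gives
\[
t\geq q\,\gcd(q,w_0)^{-2Dk-1}\geq P_i^{1/2}.
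\]
The norm of $w'$ in the coordinates given by $M_{x'}$ is at least $1$. Both bases are balanced and scalars act trivially, so its norm in the coordinates given by $M_z$ is at least $K^{-O(1)}$. Thus $\cA_x$ has height at least $P_i^{1/2-o(1)}$ at $z$, and $\cA_z\neq\cA_x$.
\end{proof}

\section{Expansion modulo prime powers}\label{secExp}

Let $\PP_\ell=\PP^{n-1}(\ZZ/\ell^k\ZZ)$ be the set of primitive column vectors modulo units. Norms of functions on finite sets refer to counting measure. Call a subgroup of $\GL(n,\FF_\ell)$ \emph{degenerate} if it is not absolutely irreducible on $\fsl_n(\FF_\ell)$. The next lemma is a version of the Bourgain--Gamburd argument \cite{BG}. We include the proof because we need it for arbitrary measures.

\begin{lem}\label{lemGap}
For $\kappa>0$ there is $c=c(\kappa,n,k)>0$ such that the following holds for all large primes $\ell$. Let $\eta$ be a probability measure on $\GL(n,\ZZ/\ell^k\ZZ)$ whose reduction modulo $\ell$ gives mass at most $\ell^{-\kappa}$ to every coset $gH$ with $H$ degenerate. Then
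\begin{equation}\label{gap}
\|\eta*f\|_2\leq\ell^{-c}\|f\|_2\qquad\text{for all $f:\PP_\ell\to\RR$ with sum zero.}
\end{equation}
\end{lem}

\begin{proof}
Write $G_i=\SL(n,\ZZ/\ell^i\ZZ)$.

{\bf Step 1: Subgroups.} A non-degenerate proper subgroup $H$ of $G_1$ has bounded order. Indeed, if $\ell$ divided $|H|$, the logarithms of the elements of order $\ell$ would span $\fsl_n(\FF_\ell)$, by irreducibility. Then $H=G_1$ by Nori's theorem \cite[Theorem B]{Nori}. So $\ell\nmid|H|$, and by Jordan's theorem $H$ has an abelian normal subgroup of bounded index. The fixed space of this subgroup in $\fsl_n$ is non-zero and $H$-invariant. The subgroup is therefore scalar.

Split $\eta$ into at most $n$ parts according to the class of the determinant modulo $n$th powers. Parts of mass below $\ell^{-\kappa/2}$ may be ignored. Normalize a remaining part, translate it on the left, and rescale each matrix by a scalar so that it lies in $G_k$. These last two operations do not affect the operator norm on $\PP_\ell$. We may thus assume that $\eta$ lives on $G_k$, and that its reduction gives mass at most $\ell^{-\kappa/3}$ to each left coset of each proper subgroup of $G_1$. The same bound then holds for every convolution power $\sigma$ of the symmetric measure $\check\eta*\eta$.

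{\bf Step 2: Bounded generation.} If a symmetric set $B\ni1$ in $G_k$ surjects onto $G_1$, then $B^{O(1)}=G_k$. To see this, let $\Gamma_i$ be the kernel of $G_k\to G_i$, so that $\Gamma_i/\Gamma_{i+1}\simeq\fsl_n(\FF_\ell)$ for $1\leq i<k$. For $\ell\geq5$ every lift of a transvection to $G_2$ has order $\ell^2$, so $G_2\to G_1$ does not split. Hence, if $k\geq2$, $B^3$ meets $\Gamma_1\setminus\Gamma_2$.

Suppose $B^{O(1)}$ contains an element of $\Gamma_i$ with image $Y\neq0$ in $\fsl_n(\FF_\ell)$. Choose an off-diagonal matrix unit $E$ with $[E,Y]\neq0$. The identity
\[
(1+tE)Y(1-tE)-(1-tE)Y(1+tE)=2t[E,Y]
\]
shows that $B^{O(1)}$ covers a line in $\Gamma_i/\Gamma_{i+1}$. Some $n^2-1$ conjugates of this line span $\fsl_n(\FF_\ell)$, so $B^{O(1)}$ covers $\Gamma_i/\Gamma_{i+1}$. A commutator with $\Gamma_1$ then provides a non-zero element at the next level.

{\bf Step 3: Flattening.} Let $\epsilon>0$ be small, and suppose $\|\sigma*\sigma\|_2>\ell^{-\epsilon}\|\sigma\|_2$. The weighted Balog--Szemer\'edi--Gowers theorem \cite[Section 1.4]{Tao} gives an $\ell^{O(\epsilon)}$-approximate subgroup $A$ and $g\in G_k$ with
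\[
|A|\leq\ell^{O(\epsilon)}\|\sigma\|_2^{-2},\qquad\sigma(gA)\geq\ell^{-O(\epsilon)} .
\]
By Step 1 the reduction $\bar A$ generates $G_1$ and has at least $\ell^{\kappa/3-O(\epsilon)}$ elements. By the product theorem \cite{BGT}, \cite{PS}, a generating $t$-approximate subgroup of $G_1$ has size at most $t^{O(1)}$ or at least $t^{-O(1)}|G_1|$. So $|\bar A|\geq\ell^{-O(\epsilon)}|G_1|$, and $\bar A^3=G_1$ by quasirandomness \cite{NP}. Step 2 now gives $|A|\geq\ell^{-O(\epsilon)}|G_k|$, whence
\begin{equation}\label{flat}
\|\sigma\|_2^2\leq\ell^{1/2}|G_k|^{-1}.
\end{equation}
The norm can drop by a factor $\ell^{-\epsilon}$ only boundedly often. Thus \eqref{flat} holds for $\sigma=(\check\eta*\eta)^{*m}$ with $m$ bounded in terms of $\kappa,n,k$.

A non-trivial irreducible representation $\pi$ of $G_k$ is non-trivial on some elementary matrix, and this matrix is conjugate to its $t^2$th power for every unit $t$. So $\dim\pi\geq(\ell-1)/2$. Plancherel's formula and \eqref{flat} give $\|\pi(\eta)\|^{4m}\ll\ell^{-1/2}$. Since $G_k$ is transitive on $\PP_\ell$, the lemma follows.
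\end{proof}

From now on $c$ is the constant belonging to $\kappa=1/(6(D+1))$, and $\cL$ is any one of the sets $\cL_t$.

\begin{lem}\label{lemMost}
Let $x$ have level $(b-1)h$. Let $z$ be a random good descendant of $x$ of level $bh$, whose law is at most $Q_b^{3\beta}$ times the uniform law on all descendants of that level. Then the law $\eta$ of $M_zM_x^{-1}$ satisfies \eqref{gap} for all $\ell\in\cL$ apart from a proportion $O(L^{-1/5})$.
\end{lem}

\begin{proof}
Take independent copies $z_0,\ldots,z_D$, and put $\cA_i=\cA(\{z_0,\ldots,z_i\})$. The set $B$ of good descendants $z$ with $\Ad(M_{z_0}^{-1}M_z)\in\cA_i$ satisfies $\cA(B)\subset\cA_i$. If $\cA_i\neq\cA_*$, Lemma \ref{lemDense} shows that $z_{i+1}\in B$ with probability at most $Q_b^{-\beta}\leq L^{-1}$. Hence $\cA_D=\cA_*$ with probability at least $1-D/L$.

On this event there are $D$ linearly independent words of length at most $D$ in the maps $\Ad(S_0^{-1}S_i)$, where $S_i=M_{z_i}M_x^{-1}$. Their independence is witnessed by a non-zero minor, whose numerator is at most $P_1^{O(1)}$ and whose denominator has no factor in $\cL$. So the $S_0^{-1}S_i$ generate a non-degenerate group modulo all but $O(\log P_1)$ of the primes $\ell\in\cL$. For such $\ell$ the $S_i$ do not lie in one coset $gH$ with $H$ degenerate. By (B2) and (B3),
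\[
\EE_{\ell\in\cL}\ \max_{g,\ H\text{ degenerate}}\eta(gH)^{D+1}\ll\frac1L+\frac{\log P_1}{|\cL|}\ll L^{-2/5}.
\]
Now apply Markov's inequality and Lemma \ref{lemGap}.
\end{proof}

\section{Equidistribution in boxes}\label{secBox}

For a good vertex $x$ and $\ell\in\cL$, let $X_\ell(x)\in\PP_\ell$ be the class of $M_x\nu_1$. A probability measure on level $bh$ is \emph{dense} if it is supported on good vertices and, when $b\geq1$, is at most $Q_b^{2\beta}$ times the uniform measure. Fix $r$ with $cr>kn$. Let $\upsilon$ be the uniform probability measure on $\PP_\ell$.

\begin{thm}\label{thmFrame}
If $z$ is a random vertex of level $J$ with dense law, then
\begin{equation}
\EE_{\ell\in\cL}\big\|\operatorname{law}(X_\ell(z))-\upsilon\big\|_1=o(1),
\end{equation}
uniformly in the box and in the law of $z$.
\end{thm}

\begin{proof}
Let $\cC_{b,\ell}$ be the convex set of non-negative measures $\lambda$ on $\PP_\ell$ with mass $|\lambda|\leq1$ and $\|\lambda-|\lambda|\upsilon\|_2\leq L^{-cb}$. We show by induction on $b$ that, uniformly over dense laws on level $bh$,
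\begin{equation}\label{ind}
\EE_{\ell\in\cL}\ \inf_{\lambda\in\cC_{b,\ell}}\big\|\operatorname{law}(X_\ell(z))-\lambda\big\|_1=o(1).
\end{equation}
The case $b=0$ is trivial. The case $b=r$ implies the theorem, since $|\PP_\ell|^{1/2}L^{-cr}=o(1)$. Let $b\geq1$, let $x$ be the ancestor of $z$ of level $(b-1)h$, and put $S=M_zM_x^{-1}$. Then
\[
X_\ell(z)=S\,X_\ell(x).
\]

{\bf Step 1: Decouple the two factors.} Given $x$, let $S,S_1,S_2,\ldots$ be independent samples from the conditional law $\eta_x$ of $S$. Let $t_0=\lceil(\log L)^2\rceil$, choose $t$ independently and uniformly in $\{0,\ldots,t_0-1\}$, and set
\[
\Theta=(t,S_1,\ldots,S_t).
\]
It is essential that $\Theta$ does not depend on $\ell$. By exchangeability and the chain rule for mutual information,
\[
I\big(X_\ell(x);S\mid\Theta\big)=\frac1{t_0}\sum_{i<t_0}I\big(X_\ell(x);S_{i+1}\mid S_1,\ldots,S_i\big)\leq\frac{\log|\PP_\ell|}{t_0}=o(1).
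\]
Let $\eta_\Theta$ and $\lambda_{\Theta,\ell}$ be the conditional laws of $S$ and $X_\ell(x)$ given $\Theta$. Pinsker's inequality gives, for every $\ell$,
\begin{equation}\label{pin}
\big\|\operatorname{law}(X_\ell(z))-\EE_\Theta\,\eta_\Theta*\lambda_{\Theta,\ell}\big\|_1=o(1).
\end{equation}

{\bf Step 2: Apply the induction hypothesis.} Suppose $b\geq2$. By \eqref{step} and (B3), the number of values of $\Theta$ is at most
\[
\exp\big(O(t_0\log P_{(b-1)h+1})\big)=Q_{b-1}^{o(1)} .
\]
With probability $1-o(1)$, $\Theta$ thus takes a value of probability at least $Q_{b-1}^{-\beta}$. The conditional law of $x$ is then at most $Q_{b-1}^\beta Q_b^{2\beta}$ times the uniform law, and so is dense. For $b=1$ it is always dense. Hence there are $\lambda'_{\Theta,\ell}\in\cC_{b-1,\ell}$ with
\[
\EE_{\Theta,\ell}\|\lambda_{\Theta,\ell}-\lambda'_{\Theta,\ell}\|_1=o(1).
\]

{\bf Step 3: Apply the spectral gap.} Outside an event of probability $Q_b^{-\beta}$, the vertex $x$ has at least $Q_b^{-\beta}$ times its uniform probability. Lemma \ref{lemMost} then applies to the law of $z$ given $x$. So $\eta_x$ satisfies \eqref{gap} with probability $1-o(1)$ over the pair $(x,\ell)$.

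We have $\eta_\Theta=\EE(\eta_x\mid\Theta)$. Let $\eta'_{\Theta,\ell}$ be the part of this average that comes from those $x$ for which \eqref{gap} holds. Then $\EE_{\Theta,\ell}\|\eta_\Theta-\eta'_{\Theta,\ell}\|_1=o(1)$, and
\[
\eta'_{\Theta,\ell}*\lambda'_{\Theta,\ell}\in\cC_{b,\ell}.
\]
Since $\cC_{b,\ell}$ is convex, \eqref{ind} follows from \eqref{pin}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmBox}]
For $X\in\PP_\ell$ let $\ZZ^n_X=\{\vm\in\ZZ^n:\vm X\equiv0\bmod\ell^k\}$, and define the Hecke operator
\[
\mathsf T_\ell\psi(\Gamma g)=\EE_{X\in\PP_\ell}\,\psi([\ZZ^n_X\,g]).
\]
It commutes with right translations. It therefore preserves the class of functions $\psi$ that are bounded by $\|\varphi\|_\infty$ and obey the modulus of continuity of $\varphi$ under right translations. Its norm on the mean-zero functions in $L^2(\GamG)$ is $O(\ell^{-c_0})$ for some $c_0=c_0(n,k)>0$ \cite{COU}. Put $\epsilon_0=c_0/(2n^2)$.

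{\bf Step 1: One prime.} Let $z$ be uniform on level $J$, and $\ell$ uniform in $\cL$. If $z$ is good, then $\Lambda(z;\ell)=\ZZ^n_{X_\ell(z)}M_z$. Divide $\{g\in G:\|g^{\pm1}\|\leq K\}$ into $L^{O(1)}$ cells such that $\|g^{-1}g'-1\|\leq1/L$ for $g,g'$ in the same cell. Consider the events that $z$ is good and $\widetilde M_z$ lies in a given cell. Those of probability below $Q_r^{-2\beta}$ have total probability $o(1)$. Conditioning on any other gives a dense law, to which Theorem \ref{thmFrame} applies. Replacing $\widetilde M_z$ by a fixed element of its cell costs $o(1)$. Hence
\begin{equation}\label{one}
\EE\,\psi([\Lambda(z;\ell)])=\EE\,\mathsf T_\ell\psi([\Lambda_z])+O\big(\operatorname{Prob}(z\text{ is not good})\big)+o(1),
\end{equation}
uniformly for $\psi$ in the above class.

{\bf Step 2: Iterate.} For $t=s,s-1,\ldots,1$, fix all the primes $\ell_a$ with $a\neq t$, and absorb $\ell_1,\ldots,\ell_{t-1}$ into the base point. Apply \eqref{one} with $\cL=\cL_t$ and $\psi=\mathsf T_{\ell_{t+1}}\cdots\mathsf T_{\ell_s}\varphi$. This shows that the average in the theorem equals
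\[
\EE\,\mathsf T_{\ell_1}\cdots\mathsf T_{\ell_s}\varphi([\Lambda_z])+O(\delta)+o(1).
\]

{\bf Step 3: Conclusion.} The function $\mathsf T_{\ell_1}\cdots\mathsf T_{\ell_s}\varphi-\int\varphi\,d\mu$ has $L^2$-norm $O(L^{-c_0s})$. A $K$-balanced lattice is the centre of an embedded ball in $\GamG$ of radius $\asymp K^{-2}$ and measure $\gg K^{-2n^2}$. The function varies by $o(1)$ on this ball. Its value at the centre is therefore $O(K^{n^2}L^{-c_0s})+o(1)=o(1)$.
\end{proof}

\section{Smooth numbers}\label{secSmooth}

We now prove Theorem \ref{thm3}(i). Here and in the next section it suffices to treat compactly supported $\varphi$. Let $y=(\log T)^C$ and $\gamma=(1-1/C)/2$. Define $\alpha$ by
\begin{equation}\label{saddle}
\sum_{p\leq y}\frac{\log p}{p^\alpha-1}=\log T,
\end{equation}
and put $\zeta(\alpha,y)=\prod_{p\leq y}(1-p^{-\alpha})^{-1}$. By Hildebrand and Tenenbaum \cite[Theorems 1--3]{HT}, we have $\alpha\to1-1/C$ and, for fixed $\xi\in(0,1]$ and large $T$,
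\begin{equation}\label{HT}
|\cS_T|\geq\frac{T^\alpha\zeta(\alpha,y)}{\log T},\qquad
\frac{|\cS_T\cap[1,\xi T]|}{|\cS_T|}\to\xi^{1-1/C}.
\end{equation}
Let $\mathbf P$ be the law under which the $u_j$ are independent and take each $y$-smooth value $u$ with probability $u^{-\alpha}/\zeta(\alpha,y)$. By \eqref{HT},
\begin{equation}\label{dom}
\text{the uniform measure on $\cS_T^N$ is at most $y^N\mathbf P$.}
\end{equation}

\begin{lem}\label{lemDrift}
There is a constant $A$ such that, for large $T$,
\begin{equation}
\mathbf P\big\{\vu\in\cS_T^N:\lambda_1([\Lambda(\vu)])<y^{-A}\big\}\leq y^{-N-1}.
\end{equation}
\end{lem}

\begin{proof}
{\bf Step 1: Reveal the primes in rounds.} Under $\mathbf P$, each $u_j$ is the product of the points of a Poisson process on the prime powers $p^i$, $p\leq y$, with intensity $p^{-i\alpha}/i$. Let $\lambda$ be the total intensity of the primes in $(y/\log y,y]$. These primes contribute all but a proportion $o(1)$ of \eqref{saddle}, so $\lambda\sim\log T/\log y$. Put $m=\lfloor\lambda-\lambda^{2/3}\rfloor$.

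Apart from an event of probability $\exp(-y^{c'})$ with $c'>0$, each process contains at least $m$ of these primes. We may then write
\[
u_j=v_j\,p_{j,1}\cdots p_{j,m},
\]
where the $p_{j,t}\in(y/\log y,y]$ are independent of one another and of $\vv$, and take no value with probability above $y^{-1+o(1)}$. If $u_j\leq T$, then $v_j\leq T(y/\log y)^{-m}=T^{o(1)}$. Fix such a $\vv$. In round $t$ we multiply the $j$th coefficient by $p_{j,t}$, for every $j$.

{\bf Step 2: A height function.} We adapt a construction from \cite{EMM}. For a rational subspace $W$ of dimension $w$ let
\[
f_W(\Lambda)=-\log_y\frac{\operatorname{covol}(\Lambda\cap W)}{(\operatorname{covol}\Lambda)^{w/n}}-Bw(n-w),\qquad B=kN+1,
\]
and let $f=\max_Wf_W$. The two trivial subspaces give the value $0$. If neither of $W,W'$ contains the other, the submodularity of covolumes gives
\[
f_{W\cap W'}+f_{W+W'}\geq f_W+f_{W'}+2B .
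\]
The subspaces with $f_W(\Lambda)>f(\Lambda)-B$, which we call \emph{critical}, therefore form a chain. One round replaces $\Lambda$ by a sublattice $\Lambda'$ of index at most $y^{kN}$, and so changes each $f_W$ by at most $B-1$.

Suppose $f(\Lambda)\geq B$. A critical $W$ then has $f_W(\Lambda)>0$. It is thus non-trivial, and $\ZZ^n\cap W$ has covolume $T^{O(1)}$. Consequently, if $\nu_j|_W\neq0$, the ideal $\nu_j(\ZZ^n\cap W)$ has a generator of size $T^{O(1)}$. Call the round \emph{irregular} if two of its primes coincide, or if one of them divides such a generator or one of the current coefficients. Only $O(\log T)$ primes are involved, so this has conditional probability at most $y^{-\gamma}$.

In a regular round,
\[
[\Lambda:\Lambda']=\prod_jp_{j,t}^k,\qquad
[\Lambda\cap W:\Lambda'\cap W]=\prod_{j:\ \nu_j|_W\neq0}p_{j,t}^k
\]
for each critical $W$. By \eqref{stable} the second product has at least $(wN+1)/n$ factors. Since $\log p_{j,t}\sim\log y$, we obtain
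\[
f(\Lambda')\leq f(\Lambda)-\frac1{2n}.
\]

{\bf Step 3: Conclusion.} The initial value of $f$ is $o(m)$. Suppose its final value exceeds $A'+2B$. Consider the last time at which $f<B$, or the start if there is none. We see that, for some $t$, the last $t$ rounds include at least $(A'+t/(4n))/(B+1)$ irregular ones. The probability of this is at most
\[
\sum_{t\geq0}2^t\,y^{-\gamma(A'+t/(4n))/(B+1)}\ll y^{-\gamma A'/(B+1)} .
\]
Take $A'$ large, and note that $\lambda_1([\Lambda])\geq y^{-f(\Lambda)-Bn}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}{\rm(i)}]
Let $L=y/2$, and fix $s$ with $\epsilon_0s>An$. Put
\[
m_i=\lceil\log y\rceil^{4(J+1-i)},\qquad m_*=s+m_1+\cdots+m_J .
\]
Choose $m_*$ disjoint intervals $\cJ\subset[L,2L]$ of length $y/(m_*\log y)$. Assign $m_i$ of them to level $i$ and coefficient $j(i)$, and the remaining $s$ to the first coefficient. By the prime number theorem with its classical error term, each contains $y^{1-o(1)}$ primes.

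Put $\lambda_\cJ=\sum_{p\in\cJ}p^{-\alpha}=y^{1/C+o(1)}$. Under $\mathbf P$, $\omega_\cJ(\vu)$ is a sum of independent indicators with means $p^{-\alpha}(1-p^{-\alpha})^N$. By Chernoff's inequality and \eqref{dom}, the event
\begin{equation}\label{many}
\omega_\cJ(\vu)\geq(1-1/m_*)\lambda_\cJ\quad\text{for all }\cJ
\end{equation}
has probability $1-o(1)$ in $\cS_T^N$. Apply the marking procedure. Exchanging the marked primes within their intervals changes each $u_j$ by a factor $1+O(1/\log y)$. By \eqref{HT}, with probability $1-o(1)$ no such exchange leaves $\cS_T^N$. By \eqref{mark}, $\vu$ is then uniformly distributed in a box with base point $\vv$. Conditions (B1)--(B3) hold, since only $O(\log T)$ primes divide $v_1\cdots v_N$.

It remains to show that $\delta$ is $o(1)$ on average. Each of the boundedly many lattices \eqref{partial} is $\Lambda(\vu')$, where $\vu'$ arises from $\vu$ by deleting the marked primes in a fixed collection of intervals. If $\vu$ is drawn from $\mathbf P$, the probability that \eqref{many} holds and $\vu'$ takes a given value $\vu_0$ is at most
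\[
\mathbf P(\vu_0)\,(1-1/m_*)^{-m_*}\leq4\,\mathbf P(\vu_0).
\]
By \eqref{dom} and Lemma \ref{lemDrift}, $\Lambda(\vu')$ is $K$-balanced with probability $1-o(1)$ under the uniform measure. Theorem \ref{thmBox} completes the proof.
\end{proof}

\section{Perfect powers}\label{secPow}

In cases (ii) and (iii) we control the cusp by counting. Let $\tau$ be the divisor function. We use van der Corput's estimate: for a fixed non-zero integer polynomial $\Phi$ and fixed $e\geq1$, $\epsilon>0$,
\begin{equation}\label{vdC}
\sum_{\substack{|x_i|\leq Y_i\\ \Phi(x)\neq0}}\tau(|\Phi(x)|)^e\ll(\log T)^{O(1)}\prod_iY_i\qquad(T^\epsilon\leq Y_i\leq T^{1/\epsilon}).
\end{equation}
It follows from the inequality $\tau(m)^e\ll\sum_{q\mid m,\ q\leq m^{\epsilon'}}\tau(q)^{O(1)}$, valid for any fixed $\epsilon'>0$ \cite{Landreau}, because the zeros of $\Phi$ modulo $p^i$ have density $O(\min(p^{-1},p^{-c'i}))$ for some $c'>0$.

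\begin{lem}\label{lemCount}
In cases {\rm(ii)} and {\rm(iii)} there is a constant $A$ such that, whenever
\[
e^{-\sqrt{\log T}}\,\xi_jT^{\theta_j}\leq X_j\leq\xi_jT^{\theta_j}\qquad(j=1,\ldots,N),
\]
the number of $\vu$ with all $u_j\leq X_j$ and
\[
\lambda_1(\Lambda(\vu))\leq Z:=(\log T)^{-A}(X_1\cdots X_N)^{k/n}
\]
is $O(X_1\cdots X_N(\log T)^{-N})$.
\end{lem}

\begin{proof}
Write $\Pi=X_1\cdots X_N$. The symbol $\lesssim$ hides a factor $(\log T)^{O(1)}$ whose exponent does not depend on $A$.

{\bf Case 1: $k=1$.} We count pairs $(\vm,\vu)$ with $0<\|\vm\|\leq Z$ and $u_j\mid\nu_j(\vm)$. By \eqref{vdC}, those for which no $\nu_j(\vm)$ vanishes number $\lesssim Z^n=(\log T)^{-An}\Pi$. Otherwise let $W$ be the common kernel of the forms vanishing at $\vm$. Each of the finitely many $W$ contributes at most
\[
T^{o(1)}Z^{\dim W}\prod_{j:\ \nu_j|_W=0}X_j .
\]
By \eqref{stable} this is smaller than $\Pi$ by a power of $T$.

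In the remaining cases $k\geq2$ and the forms are \eqref{frob}. We may discard all $\vu$ with some $u_j<X_j(\log T)^{-N}$. A short vector then gives a non-zero integer solution of
\begin{equation}\label{rel}
c_1u_1^k+\cdots+c_Nu_N^k=0,\qquad|c_j|\leq Y_j:=Z'X_j^{-k},
\end{equation}
where $Z'=nZ(\log T)^{kN}$. Note that $Y_j=T^{k/n+o(1)}$.

{\bf Case 2: $N\geq2^k$.} We follow the proof of Hua's lemma \cite[Section 2.2]{Vaughan}, with an additional linear variable. For $(X,Y)=(X_j,Y_j)$ consider the real function
\[
E(t)=\sum_{0<|c|\leq Y}\ \sum_{1\leq u\leq X}e^{2\pi\mathrm itcu^k},
\]
and put $I_i=\int_0^1E^{2^i}dt$. We claim that
\begin{equation}\label{hua}
I_i\lesssim\frac{(XY)^{2^i}}{YX^i}\qquad(1\leq i\leq k).
\end{equation}
For $i=1$ this follows from \eqref{vdC}. For $i<k$, H\"older's inequality in $c$ and $i$ Weyl differencing steps in $u$ give
\[
E(t)^{2^i}\ll\frac{(XY)^{2^i}}{YX^{i+1}}\sum_m\varrho(m)e^{2\pi\mathrm itm}.
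\]
Here $\varrho(m)$ counts certain representations $m=c\,h_1\cdots h_i\,g_h(u)$, with $|h_a|\leq X$ and $g_h$ a polynomial of degree $k-i$. So $\varrho(0)\ll YX^i$, and $\varrho(m)\ll\tau(|m|)^{i+1}$ for $m\neq0$. Multiply by $E^{2^i}$, integrate, and use \eqref{vdC}:
\[
I_{i+1}\lesssim\frac{(XY)^{2^i}}{YX^{i+1}}\big(YX^iI_i+(XY)^{2^i}\big).
\]
This proves \eqref{hua}. By H\"older's inequality and $|E|\leq2XY$, the number of solutions $(\vc,\vu)$ of \eqref{rel} with all $c_j\neq0$ is
\[
\lesssim\frac{\Pi\,Y_1\cdots Y_N}{Z'}=\Pi\,\frac{(Z')^n}{\Pi^k}\lesssim(\log T)^{-An}\Pi .
\]
Suppose next that exactly $w$ of the $c_j$ are non-zero, where $2\leq w\leq n$. Let $e(2)=1$ and $e(w)=k$ for $w\geq2^k$, with linear interpolation in between. Interpolating between $I_1$ and $I_k$ bounds the number of these solutions by
\[
\Pi\,T^{k(w-1)/n-e(w)+o(1)}.
\]
The exponent is negative. This is clear for $2^k\leq w\leq n$, and for $w<2^k$ we have $e(w)>k(w-1)/(2^k-1)\geq k(w-1)/n$.

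{\bf Case 3: $k=2$, $N=3$.} We may also discard all $\vu$ for which two coefficients have a common divisor above $(\log T)^3$. Since $Y_j=T^{1+o(1)}$, no $c_j$ in \eqref{rel} can then vanish. We may take $\vc$ primitive and, at the cost of a factor $(\log T)^3$, also $\vu$. Put $\Delta=|c_1c_2c_3|$ and
\[
\Delta_0=\gcd(c_1c_2,c_1c_3,c_2c_3)=\prod_{i<j}\gcd(c_i,c_j).
\]
By \cite[Theorem 6]{BHB}, the conic \eqref{rel} has
\[
\ll\tau(\Delta)\big(1+\Pi^{1/3}\Delta_0^{1/2}\Delta^{-1/3}\big)
\]
primitive points with $u_j\leq X_j$. Sum first over the $\vc$ with given pairwise greatest common divisors. This saves a factor $\Delta_0^{-2+o(1)}$, so the sum over these divisors converges. The total is
\[
\lesssim Y_1Y_2Y_3+\Pi^{1/3}(Y_1Y_2Y_3)^{2/3}\lesssim(\log T)^{-2A}\Pi .
\]

In each case the lemma follows on taking $A$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}{\rm(ii), (iii)}]
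Let $\sigma=\log\log T/(30J+6)$. Divide $(1,\infty)$ into consecutive short intervals $(z,z+z/\log T]$. For $1\leq i\leq J+1$ let $\cJ_i$ consist of the primes in those short intervals on which
\[
\sigma<\log\log p-10(J+1-i)\sigma\leq2\sigma .
\]
Assign $\cJ_i$ to coefficient $j(i)$ for $i\leq J$, and $\cJ_{J+1}$ to the first coefficient. All these primes lie between $\exp((\log T)^{1/(30J+6)})$ and $\exp((\log T)^{1/3})$, and
\[
\sum_{p\in\cJ_i}\frac1p\sim\sigma\to\infty .
\]
By Tur\'an's variance estimate, each $\cJ_i$ contains a divisor of its coefficient with probability $1-o(1)$. The probability that the square of one of these primes divides $u_1\cdots u_N$ is $o(1)$. So we may apply the marking procedure.

Condition on $\vv$ and on the short intervals containing the marked primes. Exchanges within these intervals change each $u_j$ by a factor $1+o(1)$, and so with probability $1-o(1)$ none of them leaves $\cU_T$. By \eqref{mark}, $\vu$ is then uniformly distributed in a box with $s=1$ and all $m_i=1$, where $L$ is the left endpoint of the short interval in $\cJ_{J+1}$. Condition (B2) holds with $\gamma=1/2$ by the prime number theorem with its classical error term, and (B3) holds by the choice of the $\cJ_i$.

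Every lattice \eqref{partial} has the form $\Lambda(u_1/e_1,\ldots,u_N/e_N)$, with $e_j\mid u_j$ and $e_j\leq\exp\sqrt{\log T}$. Its covolume is at most $(X_1\cdots X_N)^k$, where $X_j=\xi_jT^{\theta_j}/e_j$. By Lemma \ref{lemCount}, the probability that any lattice of this form has $\lambda_1([\Lambda])\leq(\log T)^{-A}$ is
\[
\ll(\log T)^{-N}\bigg(\sum_{e\leq\exp\sqrt{\log T}}\frac1e\bigg)^N=o(1).
\]
Since $K=L^{\epsilon_0}$ exceeds every power of $\log T$, $\delta$ is $o(1)$ on average, and Theorem \ref{thmBox} applies.
\end{proof}

\end{document}
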